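\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\ddb}{i\partial\bar{\partial}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{proposition}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}

\begin{document}

\title[Isolated zeros of complete vector fields]{Isolated zeros of complete holomorphic vector fields on K\"ahler and pluriclosed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A question of Ghys asks whether the second jet of a complete holomorphic vector field can vanish at an isolated zero. We prove that it cannot, in any dimension, if the manifold carries a pluriclosed metric. No compactness is assumed. On a K\"ahler manifold we show, moreover, that an isolated zero with nilpotent linear part lies on an invariant rational curve. In particular, on $\C^n$ and on every Stein manifold, a complete vector field has a non-zero eigenvalue at each of its isolated zeros.
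\end{abstract}

\maketitle

\section{Introduction}

A holomorphic vector field is complete if all its solutions are defined for every complex time. Although this is a global condition, it restricts the germs of the vector field at its zeros. For instance, the solutions of $z^3\partial/\partial z$ are multivalued in every neighborhood of the origin, so this germ occurs in no complete vector field. Ghys asked whether the same happens in every dimension: \emph{must the second jet of a complete vector field be non-zero at an isolated zero?} The question was raised for compact manifolds. Since \cite{Reb} it has been studied on arbitrary manifolds and for semicomplete germs, and we refer to \cite{RR-survey} for a survey. The complete vector fields $x^k\partial/\partial y$ on $\C^2$ show that the zero has to be isolated.

In dimension $2$ the answer is affirmative by a theorem of Rebelo \cite{Reb}, and the possible singularities are well understood, see \cite{GR,Guillot}. The argument starts from a separatrix, that is, an invariant analytic curve through the zero, which is provided by the theorem of Camacho and Sad \cite{CS}. In every higher dimension there are isolated zeros without separatrices \cite{GL,LO}, and the published results known to us need additional structure. Rebelo and Reis answered the question for compact threefolds whose automorphism group has dimension at least $2$. Under a similar hypothesis they proved that the linear part cannot vanish on a Stein threefold (see \cite[Section 6]{RR-survey}). On compact K\"ahler manifolds one can appeal to the structure theory of automorphism groups of Fujiki and Lieberman \cite{Fujiki,Lieberman}. That theory has no counterpart on open manifolds such as $\C^n$, where complete flows can be highly transcendental.

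Our starting point is the study of Euler-Arnold vector fields by Elshafei, Ferreira and Reis \cite{EFR}, which builds on \cite{RR-Uniformizing}. They determine the domain of each solution by comparing its height with the elapsed time. The basic obstruction to completeness is an \emph{idempotent}, an invariant line with solutions $v/(t_0-t)$. Idempotents come from the singular points of the foliation that a homogeneous quadratic vector field induces at infinity. For an arbitrary isolated zero the projective space at infinity is of little use, since the leading homogeneous part may be very degenerate. We replace it by a compact space of closed subsets of the time plane. To a point $z$ near the zero we attach the set of times at which the solution through $z$ is outside a fixed ball, and we rescale this set. The role of the idempotents is played by the sets which look like a single point $t_0$. We prove that such sets must occur, and obtain the following.

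\begin{teo}\label{teo:jet}
Let $M$ be a complex manifold of any dimension, compact or not, which admits a pluriclosed Hermitian metric. If $X$ is a complete holomorphic vector field on $M$ and $p$ is an isolated zero of $X$, then the second jet of $X$ at $p$ does not vanish.
\end{teo}

A Hermitian metric is pluriclosed if its $(1,1)$-form is $\partial\db$-closed. K\"ahler metrics are pluriclosed, and every compact surface has a pluriclosed metric \cite{Gauduchon}. Complete vector fields lift to coverings, so it is enough that the metric exist on some covering of $M$. The theorem therefore applies to all locally conformally K\"ahler manifolds as well. The metric need not be complete, nor related to $X$ in any way.

When the metric is K\"ahler, the approximate idempotents converge to an exact one.

\begin{teo}\label{teo:kahler}
Let $X$ be a complete holomorphic vector field on a K\"ahler manifold $M$, and let $p$ be an isolated zero at which the linear part of $X$ is nilpotent (possibly zero). Then some non-constant solution $y:\C\to M$ of $X$ extends to a holomorphic map $\C\PP(1)\to M$ with $y(\infty)=p$.
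\end{teo}

This settles Ghys' question for Stein manifolds in a stronger form.

\begin{coro}\label{cor:stein}
Let $p$ be an isolated zero of a complete holomorphic vector field $X$ on $M$.
\begin{itemize}
\item[(a)] If $M$ is Stein, then the linear part of $X$ at $p$ has a non-zero eigenvalue.
\item[(b)] If $M$ is K\"ahler, then $X$ has a separatrix through $p$.
\end{itemize}
\end{coro}

We do not answer the question for manifolds none of whose coverings is pluriclosed, nor for arbitrary semicomplete germs. Remark~\ref{obs:limits} explains what is missing.

The paper has three parts. Sections \ref{sec:prelim}, \ref{sec:exit} and \ref{sec:area} introduce the approximate idempotents and the area of the excursion which the corresponding solutions make away from $p$. Section~\ref{sec:bott} is the core of the argument. It shows that the Monge-Amp\`ere mass of the exit time is carried by the approximate idempotents. In Sections \ref{sec:small} and \ref{sec:proofs} we deduce that some excursions have small area and prove the statements above.

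Besides \cite{EFR,RR-Uniformizing}, we borrow three ideas. The plurisubharmonic variation of the diameters of planar sets goes back to Yamaguchi \cite{Yamaguchi}, see also \cite{Slodkowski}. The algebra in Section~\ref{sec:bott} is that of Bott's vanishing theorem and of its localization by residues \cite{Bott,BB}. The use of pluriclosed metrics to control the area of a family of discs is due to Ivashkovich \cite{Iva}.

\section{Plurisubharmonic functions and pluriclosed metrics}\label{sec:prelim}

We collect here the standard facts needed later. They can be found in \cite{Demailly}, Sections I.5, III.3, III.4 and III.7. We abbreviate plurisubharmonic to psh.

\begin{teo}\label{teo:psh}
\begin{itemize}
\item[(a)] {\rm (Richberg)} Let $h$ be a continuous strictly psh function on a complex manifold and let $\varepsilon$ be a positive continuous function. There is a smooth psh function $\tilde h$ with $h\le\tilde h\le h+\varepsilon$.
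\item[(b)] {\rm (Bedford-Taylor)} If $h$ is a locally bounded psh function on an open subset of $\C^k$, then $(\ddb h)^k$ is a positive Radon measure. If two such functions are defined near a closed ball and agree near its boundary, then their measures give the same mass to the ball.
\item[(c)] {\rm (Demailly)} Let $h$ be psh near $0\in\C^n$ and smooth away from $0$. Assume that $h\le\varepsilon\log|z|+C$ for some $\varepsilon>0$. Then the measure $(\ddb h)^n$ is well defined and has positive mass at $0$. For every test function $\chi$ equal to $1$ near $0$,
\[
\int\chi\,(\ddb h)^n=\int i\db\chi\wedge\partial h\wedge(\ddb h)^{n-1}.
\]
\end{itemize}
\end{teo}

It will be convenient to modify the metric so that it vanishes near the zero of the vector field.

\begin{lemma}\label{lem:sigma}
Let $M$ carry a pluriclosed metric and let $p\in M$. There are an arbitrarily small coordinate ball $B$ centered at $p$, relatively compact in its chart, and a smooth $(1,1)$-form $\sigma\ge0$ on $M$ such that $\partial\db\sigma=0$, $\sigma=0$ near $p$, and $\sigma>0$ at the points of $\partial B$. If $M$ is K\"ahler, we can also require $d\sigma=0$.
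\end{lemma}

\begin{proof}
Choose coordinates in which the form $\omega_M$ of the metric equals $\omega_0=\ddb|z|^2$ at $p$. Since $\omega_M-\omega_0$ is real and $\partial\db$-closed, it equals $\db\alpha+\partial\bar\alpha$ near $p$ for some $(1,0)$-form $\alpha$. The first order Taylor polynomial of $\alpha$ contributes a constant form to this expression, and that form vanishes at $p$. Subtracting the polynomial, we may assume that $\alpha=O(|z|^2)$.

Multiply $\alpha$ by a cut-off function of $z/\varepsilon$ equal to $0$ for $|z|\le\varepsilon$ and to $1$ for $|z|\ge2\varepsilon$. This changes $\omega_M$ by $O(\varepsilon)$. For small $\varepsilon$ we obtain a pluriclosed metric which equals $\omega_0$ on $B=\{|z|<\varepsilon\}$. In the K\"ahler case, write $\omega_M-\omega_0=\ddb f$ with $f=O(|z|^3)$ and cut off $f$ instead.

Finally, replace $\omega_0$ on $B$ by $\ddb h(|z|^2)$, where $h$ is smooth, convex, constant near $0$, and $h(x)=x$ for $x\ge\varepsilon^2/4$.
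\end{proof}

\section{Exit times near an isolated zero}\label{sec:exit}

Until the end of Section~\ref{sec:small}, $X$ is a complete vector field on a pluriclosed manifold $M$ of dimension $n$. We denote its flow by $\phi_t$, $t\in\C$, and we fix an isolated zero $p$ with nilpotent linear part. Take $B$ and $\sigma$ as in Lemma~\ref{lem:sigma}, with $p$ the only zero of $X$ in $\overline B$. Rescale the coordinates so that $B$ is the unit ball of $\C^n$, and put $B^*=B\setminus\{0\}$. The letters $c$ and $C$ stand for positive constants which may change from line to line.

For $z\in B^*$, let
\[
E_z=\{t\in\C:\phi_t(z)\notin B\}\qquad\text{and}\qquad R(z)=\dist(0,E_z).
\]
The set $E_z$ is closed, and it is non-empty by Liouville's theorem. We first compare the exit time $R(z)$ with the height $|z|$.

\begin{lemma}\label{lem:height}
There is an integer $\mu\ge1$ such that $|z|\le CR(z)^{-1/\mu}$ on $B^*$. Furthermore, $R(z)\ge c|z|^{-1/(2n)}$ for $z$ near $0$. In particular, $R(z)\to\infty$ if and only if $z\to0$.
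\end{lemma}

\begin{proof}
Cauchy's estimate gives $|X(z)|\le1/R(z)$. Since the zero is isolated, the Nullstellensatz gives $|z|^\mu\le C|X(z)|$ on $\overline B$ for some $\mu$. This proves the first inequality.

The linear part $\Lambda$ of $X$ is nilpotent, so $\|e^{t\Lambda}\|\le C(1+|t|)^{n-1}$. Let $\rho\ge1$ and $|t|\le\rho$. Suppose that the solution through $z$ stays in $B$ along the segment $[0,t]$, and let $m$ be its maximal norm there. Variation of constants yields
\[
m\le C_0\rho^n(|z|+m^2)
\]
with a fixed $C_0\ge1$. If $|z|\le(8C_0^2\rho^{2n})^{-1}$, this inequality prevents $m$ from reaching the value $2C_0\rho^n|z|<1$. By continuity $R(z)\ge\rho$, and the second inequality follows.
\end{proof}

To a non-empty closed set $E\subset\C$ and a point $\tau\notin E$ we associate
\[
u_E(\tau)=-\log\dist(\tau,E),\qquad
w_E(\tau)=\frac13\log\max_{t_1,t_2\in E}\frac{|t_1-t_2|}{|t_1-\tau|^2\,|t_2-\tau|^2},
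\]
and $v_E=\max(w_E,u_E-10)$. With $s_j=1/(t_j-\tau)$, the quotient above equals $|s_1s_2(s_1-s_2)|$. Hence the maximum is attained, $w_E\le u_E+1$ and $|v_E-u_E|\le10$. We give the family of closed sets the Hausdorff topology of the compact sets $E\cup\{\infty\}\subset\C\PP(1)$. Then $u_E(\tau)$, $e^{w_E(\tau)}$ and $v_E(\tau)$ are continuous in $(E,\tau)$.

Put $u(z)=u_{E_z}(0)=-\log R(z)$, $w(z)=w_{E_z}(0)$ and $v(z)=v_{E_z}(0)$. Since $E_{\phi_t(z)}=E_z-t$, we have
\begin{equation}\label{eq:covariance}
v(\phi_{T\tau}(z))+\log|T|=v_{E_z/T}(\tau)
\end{equation}
whenever $T\in\C^*$ and $\phi_{T\tau}(z)\in B$. The same identity holds for $u$ and for $w$.

\begin{lemma}\label{lem:psh}
The set $E_z$ depends continuously on $z\in B^*$. The functions $u$, $w$ and $v$ are finite, continuous and psh on $B^*$.
\end{lemma}

\begin{proof}
If a solution maps an open disc into $\overline B$, then it maps it into $B$. Indeed, if it took a value $q\in\partial B$, the maximum principle applied to $\langle\phi_t(z),q\rangle$ would make it constant, whereas $X(q)\ne0$.

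It follows that $E_z$ has no isolated points, so $w$ is finite. It also follows that, if $z_j\to z$, an open disc which misses infinitely many $E_{z_j}$ misses $E_z$. On the other hand, the set $\{(z,t):t\in E_z\}$ is closed. This proves the continuity statements.

Now fix $z_0\in B^*$ and $t_1\in\partial E_{z_0}$, and let $q=\phi_{t_1}(z_0)\in\partial B$. The function $\langle\phi_t(z),q\rangle-1$ is holomorphic near $(z_0,t_1)$ and vanishes at that point. It does not vanish when $\phi_t(z)\in B$, so it is not identically zero for $z=z_0$. The Weierstrass preparation theorem gives a monic polynomial $W_1(z,\cdot)$ with holomorphic coefficients such that $W_1(z_0,t)=(t-t_1)^{k_1}$ and all the roots of $W_1(z,\cdot)$ lie in $E_z$.

Let $(t_1,t_2)$ realize the maximum in the definition of $w(z_0)$. By the maximum principle both points lie in $\partial E_{z_0}$. Let $W_1$ and $W_2$ be the corresponding polynomials, and put
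\[
H(z)=\prod\frac{t-t'}{t^2\,t'^2},
\]
where $t$ and $t'$ run over the roots of $W_1(z,\cdot)$ and of $W_2(z,\cdot)$, with multiplicity. The function $H$ is holomorphic and non-zero near $z_0$. Thus $(3k_1k_2)^{-1}\log|H|$ is a pluriharmonic minorant of $w$ which equals $w$ at $z_0$. This gives the sub-mean value inequality for $w$ at $z_0$. The argument for $u$ is the same, with a single polynomial, and $v=\max(w,u-10)$.
\end{proof}

The difference $w-u$ is very negative when, at the scale $R(z)$, the set $E_z$ resembles a single point. This is what happens along an idempotent, and it motivates the following definition.

\begin{definition}
The set of \emph{approximate idempotents} is the open set $\A=\{z\in B^*:w(z)<u(z)-2\}$.
\end{definition}

\begin{lemma}\label{lem:annulus}
Let $z\in\A$, $R=R(z)$, and let $t_0\in E_z$ satisfy $|t_0|=R$. Then
\[
E'_z:=E_z\cap\{|t-t_0|\le4R\}\ \subset\ \{|t-t_0|<R/16\},
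\]
and $|\phi_t(z)|\le CR^{-1/\mu}$ on the annulus $R\le|t-t_0|\le3R$.
\end{lemma}

\begin{proof}
If $t\in E'_z$, then $|t|\le5R$ and
\[
|t-t_0|\le e^{3w(z)}|t|^2R^2<25e^{-6}R<R/16.
\]
The annulus is therefore at distance at least $R/2$ from $E_z$, and Lemma~\ref{lem:height} applies to $\phi_t(z)$.
\end{proof}

\section{The area of an excursion}\label{sec:area}

By Lemma~\ref{lem:annulus}, the solution through a point $z\in\A$ maps the disc $|t-t_0|<2R$ to a disc in $M$ which leaves $B$ and whose boundary is close to $p$. Choose $r_1>0$ so small that, for $z\in\A$ with $|z|<r_1$, the annulus of that lemma is mapped into the interior of the set where $\sigma$ vanishes. For these points we define
\[
a(z)=\int_{|t-t_0|<2R}(t\mapsto\phi_t(z))^*\sigma .
\]
Since $\phi_{t_0}(z)\in\partial B$, this number is positive.

\begin{lemma}\label{lem:area}
The function $a$ does not depend on the choice of $t_0$, and it is pluriharmonic. If $d\sigma=0$, it is locally constant.
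\end{lemma}

\begin{proof}
Fix $z$ and $t_0$, and let $\Delta=\{|t-t_0|<2R(z)\}$. Let $z'$ vary in a small neighborhood $U$ of $z$. By Lemmas \ref{lem:psh} and \ref{lem:annulus}, every point $t_0'$ of $E_{z'}$ nearest to $0$ is within $R(z)/8$ of $t_0$. Thus the disc $|t-t_0'|<2R(z')$ differs from $\Delta$ only inside the annulus $R(z)<|t-t_0|<3R(z)$.

If $U$ is small, the pull-back of $\sigma$ by $(z',t)\mapsto\phi_t(z')$ vanishes on the product of $U$ with this annulus. Hence $a|_U$ is the integral, along the fibers of $U\times\Delta\to U$, of a $\partial\db$-closed $(1,1)$-form with fiberwise compact support. This integration commutes with $\partial$ and $\db$, and both statements follow.
\end{proof}

The area controls the set of times spent outside $B$.

\begin{lemma}\label{lem:cover}
For each $z$ as above there is an integer $N\le Ca(z)$ such that $E'_z$ is covered by $N$ open discs of radius $N$ with centers in $E'_z$.
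\end{lemma}

\begin{proof}
By compactness, the $\sigma$-area of the disc $\{\phi_t(q):|t|<1/4\}$, counted with multiplicity, is bounded below by a positive constant for $q\in\partial B$. Choose a maximal family of points of $\partial E'_z$ with mutual distances at least $1/2$. The solution maps these points to $\partial B$, and the discs of radius $1/4$ around them are disjoint. They lie in the disc defining $a(z)$, provided that $r_1$ is small. Therefore the number $N$ of points is at most $Ca(z)$.

By maximality, the open discs of radius $1/2$ around these points cover $\partial E'_z$. Every vertical line meeting the compact set $E'_z$ meets its boundary, so the projection of $E'_z$ to the real axis has length at most $N$. Consequently every point of $E'_z$ is within $N/2$ of $\partial E'_z$, and so it is at distance less than $(N+1)/2\le N$ from a chosen point.
\end{proof}

\section{A localized form of Bott's vanishing theorem}\label{sec:bott}

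So far we do not even know that $\A$ is non-empty. In this section we construct a differential form which is supported over $\A$ and has non-zero flux at the origin. As $X$ is not homogeneous, we introduce the time scale as an additional complex variable $T$.

Theorem~\ref{teo:psh}(a), applied to $u+|z|^2/2$ and to $v+|z|^2/2$, gives smooth psh functions $\tilde u$ and $\tilde v$ on $B^*$ with
\begin{equation}\label{eq:smoothing}
0\le\tilde u-u\le|z|^2\qquad\text{and}\qquad0\le\tilde v-v\le|z|^2 .
\end{equation}
On $B^*\times\C^*$, with coordinates $(z,T)$, we put
\[
\lambda=\tilde u+\log|T|,\qquad b=\tilde v-\tilde u,\qquad\theta=\partial\log|T|=\frac{dT}{2T},\qquad Y=TX,\qquad D=2T\frac{\partial}{\partial T}.
\]
The vector fields $Y$ and $D$ are holomorphic and everywhere independent. They satisfy $\theta(Y)=0$ and $\theta(D)=D\lambda=1$. By (\ref{eq:smoothing}),
\begin{equation}\label{eq:inA}
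b(z)\le-3\quad\Longrightarrow\quad z\in\A .
\end{equation}
We will work on the $(n+1)$-dimensional manifold
\[
\Sigma=\{(z,T):0<|z|<r_0,\ -7<\lambda<-2\},
\]
where $r_0<r_1$ is small. On $\Sigma$ we have $e^{-8}R(z)<|T|<R(z)$.

\subsection{Averages along the flow}

Let $\DD$ be the unit disc. On the set $\{\lambda<-1\}$ we have $|T|<R(z)/e$. For each test function $g\in C^\infty_c(\DD,\C)$ we can therefore define on this set the smooth function
\[
f_g(z,T)=\int_\DD\big(\tilde v(\phi_{T\tau}(z))+\log|T|\big)\,g(\tau)\,dA(\tau).
\]
Denote the expression in parentheses by $V(z,T,\tau)$. It is psh in $(z,T)$. Moreover $|V-\lambda|\le C$, because $R(\phi_{T\tau}(z))$ lies between $R(z)/2$ and $2R(z)$. We have $YV=\partial_\tau V$ and $DV=2\tau\partial_\tau V+1$. Integration by parts gives
\begin{equation}\label{eq:derivatives}
Yf_g=-f_{\partial_\tau g}\qquad\text{and}\qquad Df_g=\int_\DD g\,dA-2f_{\partial_\tau(\tau g)} .
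\end{equation}
Thus, up to constants, the derivatives of an average along $Y$ and $D$ are again averages.

For a homogeneous vector field, the idempotents are the lines along which it is non-zero and parallel to the radial vector field. The next lemma is the analogue of this fact.

\begin{lemma}\label{lem:independent}
If $r_0$ is small, there are averages $f_1,\dots,f_k$ with the following property. On $\Sigma\cap\{b>-7\}$, the pair of vectors $\big((Yf_j)_j,(Df_j)_j\big)$ stays in a compact subset of the space of linearly independent pairs in $\C^k$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the family of closed sets $E\subset\C$ such that $-8\le u_E(0)\le-2$ and $w_E(0)\ge u_E(0)-8$. This family is compact.

\medskip
\noindent{\it Claim:} For each $E\in\mathcal E$, the distributions $\partial_\tau v_E$ and $2\tau\partial_\tau v_E+1$ on $\DD$ are linearly independent.

\begin{proof}[Proof of the Claim]
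Suppose that $(c_1+2c_2\tau)\partial_\tau v_E+c_2=0$ with $(c_1,c_2)\ne(0,0)$. On a neighborhood of $0$ we have $v_E=w_E$. Choose $\tau_0$ in this neighborhood with $c_1+2c_2\tau_0\ne0$. Near $\tau_0$ the derivative $\partial_\tau w_E=-c_2/(c_1+2c_2\tau)$ is holomorphic, so $w_E$ is harmonic.

Let $t_1\ne t_2$ realize the maximum defining $w_E(\tau_0)$. The function
\[
\tfrac13\log|t_1-t_2|-\tfrac23\log|(\tau-t_1)(\tau-t_2)|
\]
is a harmonic minorant of $w_E$ which equals $w_E$ at $\tau_0$. The two functions therefore agree near $\tau_0$. Differentiating, we obtain
\[
\frac{1}{3(\tau-t_1)}+\frac{1}{3(\tau-t_2)}=\frac{c_2}{c_1+2c_2\tau}.
\]
The left side has two poles and the right side has at most one, a contradiction.
\end{proof}

By the Claim, for each $E\in\mathcal E$ there are two test functions on which the two distributions have non-zero determinant. The same test functions work for nearby sets. By compactness there are $g_1,\dots,g_k$ such that, as $E$ ranges over $\mathcal E$, the values of the two distributions on $g_1,\dots,g_k$ form a compact set of independent pairs in $\C^k$. Put $f_j=f_{g_j}$.

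If $(z,T)\in\Sigma$ and $b(z)>-7$, then $E=E_z/T$ belongs to $\mathcal E$ by (\ref{eq:smoothing}). By (\ref{eq:covariance}), (\ref{eq:smoothing}) and Lemma~\ref{lem:height}, $V(z,T,\cdot)-v_E$ tends to $0$ uniformly on $\DD$ as $z\to0$. In view of (\ref{eq:derivatives}), the pair in the statement is as close as we wish to the above compact set when $r_0$ is small.
\end{proof}

\subsection{An auxiliary metric of finite volume}

\begin{lemma}\label{lem:metric}
If $r_0$ is small, there is a K\"ahler form $\omega$ on $\Sigma$ with the following properties, where norms and volumes refer to $\omega$.
\begin{itemize}
\item[(a)] $|df|+|\partial\db f|\le C$ for each of the functions $f=\lambda,\ b,\ f_j,\ Yf_j,\ Df_j$.
\item[(b)] $\Sigma$ has finite volume.
\item[(c)] The integral of $|\theta|^2$ over $\Sigma\cap\{L\le\log|T|\le L+1\}$ is bounded independently of $L$.
\end{itemize}
\end{lemma}

\begin{proof}
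Every test function is a linear combination of non-negative test functions of integral $1$. By (\ref{eq:derivatives}), the functions in (a) are then linear combinations of $1$ and of finitely many smooth psh functions $P_l$ on $\{\lambda<-1\}$ which satisfy $|P_l-\lambda|\le C$. Here we include $\lambda$ and $\lambda+b=\tilde v+\log|T|$ among the $P_l$. Put $s=1/T$ and
\[
\Psi=\sum_le^{P_l},\qquad\omega=\ddb\big(\Psi+|z|^2+|s|^2\big).
\]
Since $\ddb e^{P_l}=e^{P_l}(\ddb P_l+i\partial P_l\wedge\db P_l)$ and the $P_l$ are bounded on $\Sigma$, property (a) holds.

We have $0<\Psi\le Ce^\lambda$. Choose a constant $A>2\sup\Psi$ and set
\[
\psi_0=\begin{cases}
A\log|s|+\max\big(\Psi,\,A(\lambda+\frac32)\big)&\text{if }\lambda<-1,\\[2pt]
A(\tilde u+\frac32)&\text{if }\lambda\ge-1\text{ or }s=0.
\end{cases}
\]
The two formulas agree near $\lambda=-1$. Along $\{z=0,\ s\ne0\}$ the function extends continuously by $A\log|s|$. Thus $\psi=\psi_0+|z|^2+|s|^2$ is a continuous psh function of $(z,s)$ on $(B\times\C)\setminus\{0\}$, and it tends to $-\infty$ at the origin. On $\Sigma$ we have $\ddb\psi=\omega$.

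Fix a small ball around the origin of $\C^{n+1}$. It contains $\Sigma$ if $r_0$ is small. For large $m$ the bounded psh functions $\max(\psi,-m)$ all agree near the boundary of this ball. By Theorem~\ref{teo:psh}(b), they have the same Monge-Amp\`ere mass on it. Letting $m\to\infty$ gives (b).

For small $s\ne0$, the function $\psi(\cdot,s)$ is bounded and psh near $\{|z|\le1/2\}$. Near the boundary of this ball it equals $A\tilde u+|z|^2$ plus a constant. Its Monge-Amp\`ere mass is therefore independent of $s$. Hence the integrals of $\omega^n$ over the slices of $\Sigma$ with $T$ constant are uniformly bounded. As $|\theta|^2\omega^{n+1}$ is a constant multiple of $i\theta\wedge\bar\theta\wedge\omega^n$, Fubini's theorem gives (c).
\end{proof}

\subsection{The flux}

Fix a smooth non-decreasing function $\chi$ on $\R$ with $\chi=0$ on $]-\infty,0]$ and $\chi=1$ on $[1,+\infty[$. For large $L$, let
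\[
\chi_L=\chi(-\tilde u-L).
\]
This function of $z$ equals $1$ near $0$, and its support shrinks to $\{0\}$ as $L\to\infty$. Since $\partial\tilde u=\partial\lambda-\theta$, we have $|d\chi_L|\le C(1+|\theta|)$ on $\Sigma$. On the support of $d\chi_L$ in $\Sigma$ we have $\log|T|=L+O(1)$. Lemma~\ref{lem:metric} and the Cauchy-Schwarz inequality then give
\begin{equation}\label{eq:cutoff}
\|d\chi_L\|_{L^2(\Sigma)}\le C\qquad\text{and}\qquad\lim_{L\to\infty}\|d\chi_L\|_{L^1(\Sigma)}=0 .
\end{equation}

\begin{proposition}\label{prop:flux}
There is a smooth $(n+1,n)$-form $\Xi$ on $\Sigma$ such that
\begin{itemize}
\item[(i)] $\Xi$ is supported in $S=\Sigma\cap\{-5\le\lambda\le-4,\ b\le-5\}$;
\item[(ii)] $|\Xi|\le C|\theta|$ and $|\db\Xi|\le C$;
\item[(iii)] $\int_\Sigma\db\chi_L\wedge\Xi$ tends to a limit $\Phi\ne0$ as $L\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
On $\Sigma\cap\{b>-7\}$, let $(e_1,\dots,e_k)$ be the solution of least norm of the linear system
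\[
\sum_je_j\,Yf_j=0,\qquad\sum_je_j\,Df_j=1 .
\]
It is a smooth function of the pair considered in Lemma~\ref{lem:independent}. By that lemma and Lemma~\ref{lem:metric}(a), $e_j$ and $de_j$ are bounded. Define $(1,0)$-forms on $\Sigma$ by
\[
\beta=\chi(b+6)\Big(\sum_je_j\,\partial f_j-\partial\lambda\Big),\qquad\gamma_0=\partial\tilde u=\partial\lambda-\theta,\qquad\gamma=\gamma_0+\beta .
\]
By Lemma~\ref{lem:metric}(a), the forms $\beta$, $\db\gamma_0$ and $\db\gamma$ are bounded.

We have $\gamma_0(D)=\beta(D)=0$ on $\Sigma$. Where $b>-5$, we have $\gamma=\sum e_j\partial f_j-\theta$, so that $\gamma(Y)=0$ as well. Contraction with a holomorphic vector field anticommutes with $\db$. Hence $D$ annihilates $\db\gamma_0$ and $\db\gamma$, and $Y$ annihilates $\db\gamma$ where $b>-5$. We will use the following two facts from linear algebra in dimension $n+1$.
\begin{itemize}
\item[($*$)] A form of type $(n+1,l)$ annihilated by $D$ is zero. A form of type $(n,l)$ annihilated by both $D$ and $Y$ is zero.
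\end{itemize}

Let $\kappa=\chi(\lambda+5)$ and put
\[
\Xi=\db\kappa\wedge\theta\wedge\gamma\wedge(\db\gamma)^{n-1},\qquad
\Xi_0=\db\kappa\wedge\theta\wedge\gamma_0\wedge(\db\gamma_0)^{n-1}.
\]
By ($*$), the form $\gamma\wedge(\db\gamma)^{n-1}$ vanishes where $b>-5$. This proves (i).

The identity $\theta\wedge\gamma=\theta\wedge(\partial\lambda+\beta)$ gives $|\Xi|\le C|\theta|$. By ($*$) we also have $\gamma_0\wedge(\db\gamma)^n=0$. Therefore
\[
\db\Xi=\db\kappa\wedge\theta\wedge(\db\gamma)^n=\db\kappa\wedge\partial\lambda\wedge(\db\gamma)^n,
\]
which is bounded. This proves (ii).

To prove (iii) we compare $\Xi$ with $\Xi_0$. Let $Q_m=\sum_{j=0}^m(\db\gamma)^j\wedge(\db\gamma_0)^{m-j}$ and $Q_{-1}=0$. A direct computation gives
\[
\gamma\wedge(\db\gamma)^{n-1}-\gamma_0\wedge(\db\gamma_0)^{n-1}=\beta\wedge Q_{n-1}-\db\big(\gamma_0\wedge\beta\wedge Q_{n-2}\big).
\]
The form $\db\chi_L\wedge\db\kappa\wedge\theta$ is $\db$-closed and has compact support in $\Sigma$. By Stokes' theorem, the exact term does not contribute to the integral. In the other term we may replace $\theta$ by $\partial\lambda$, because $\gamma_0\wedge\beta\wedge Q_{n-1}=0$ by ($*$). Thus
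\[
\int_\Sigma\db\chi_L\wedge(\Xi-\Xi_0)=\int_\Sigma\db\chi_L\wedge\db\kappa\wedge\partial\lambda\wedge\beta\wedge Q_{n-1}.
\]
All factors other than $\db\chi_L$ are bounded, so this integral tends to $0$ by (\ref{eq:cutoff}).

It remains to compute the flux of $\Xi_0$. The form $\db\chi_L\wedge\gamma_0\wedge(\db\gamma_0)^{n-1}$ is the pull-back of a form of top degree on $B^*$. For fixed $z$, the integral of $\db\kappa\wedge\theta$ with respect to $T$ equals $\pi i$. By Lemma~\ref{lem:height}, $\tilde u\le\frac1{2n}\log|z|+C$ near $0$, so $\tilde u$ extends as a psh function and Theorem~\ref{teo:psh}(c) applies. It shows that $\int_\Sigma\db\chi_L\wedge\Xi_0$ is a fixed non-zero multiple of $\int_B\chi_L(\ddb\tilde u)^n$. The latter integral tends to the mass of $(\ddb\tilde u)^n$ at $0$, which is positive.
\end{proof}

\section{Excursions of small area}\label{sec:small}

Proposition~\ref{prop:flux} and (\ref{eq:inA}) already imply that $\A$ accumulates at the origin. Since $\db\Xi$ is integrable, the flux can also be computed with cut-off functions built from the area $a$. This bounds the growth of $a$.

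\begin{proposition}\label{prop:small}
\begin{itemize}
\item[(a)] If $d\sigma=0$, there is a sequence $z_j\to0$ in $\A$ along which $a$ is bounded.
\item[(b)] In general, for every $\varepsilon>0$ there is a sequence $z_j\to0$ in $\A$ with $a(z_j)\le R(z_j)^\varepsilon$.
\end{itemize}
\end{proposition}

\begin{proof}
If either statement fails, then $a(z)\to\infty$ as $z\to0$ in $\A$. Assume this, and put
\[
h_L=\chi\Big(\frac{\log a}{L}-1\Big).
\]
By (\ref{eq:inA}), $h_L$ is smooth on a neighborhood of $S$. For each $L$ it equals $1$ when $z$ is close enough to $0$. For each $r>0$, the function $a$ is bounded on the compact set $\{b\le-5,\ r\le|z|\le r_0\}$. Hence there are numbers $r_L\to0$ such that $h_L$ and $\chi_L$ both vanish on $S\cap\{|z|\ge r_L\}$.

It follows that $(h_L-\chi_L)\Xi$ has compact support in $\Sigma$ for large $L$. By Stokes' theorem and Proposition~\ref{prop:flux}(ii),
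\[
\Big|\int_\Sigma\db(h_L-\chi_L)\wedge\Xi\Big|=\Big|\int_\Sigma(h_L-\chi_L)\,\db\Xi\Big|\le C\,\mathrm{vol}\big(\Sigma\cap\{|z|<r_L\}\big).
\]
The right side tends to $0$ because $\Sigma$ has finite volume. Therefore
\begin{equation}\label{eq:fluxarea}
\lim_{L\to\infty}\int_\Sigma\db h_L\wedge\Xi=\Phi\ne0 .
\end{equation}
If $d\sigma=0$, then $h_L$ is locally constant by Lemma~\ref{lem:area}. This contradicts (\ref{eq:fluxarea}) and proves (a).

For (b) we need an energy estimate. Fix a large $L_0$ and let $S'=S\cap\{\chi_{L_0}=1\}$.

\medskip
\noindent{\it Claim:} $d\log a$ is square integrable on $S'$.

\begin{proof}[Proof of the Claim]
The function $a$ is pluriharmonic, so it is harmonic for the K\"ahler metric $\omega$ on $\Sigma\cap\{z\in\A\}$. Let $\zeta$ be a real test function on this set. Multiplying the equation $\Delta a=0$ by $\zeta^2/a$ and integrating by parts, we get $\int\zeta^2|d\log a|^2=2\int\zeta\langle d\zeta,d\log a\rangle$. Hence
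\[
\int\zeta^2|d\log a|^2\le4\int|d\zeta|^2 .
\]
Take $\zeta=\chi(\lambda+6)\,\chi(-3-\lambda)\,\chi(-3-b)\,(\chi_{L_0}-\chi_L)$, which is admissible by (\ref{eq:inA}). By Lemma~\ref{lem:metric} and (\ref{eq:cutoff}), the right side is bounded independently of $L$. Since $\zeta\to1$ on $S'$ as $L\to\infty$, the Claim follows from Fatou's lemma.
\end{proof}

Suppose that (b) fails, so that $a>R^\varepsilon$ on $\A$ near $0$. For large $L$, the support of $\db h_L\wedge\Xi$ is contained in $S'$. On this support $\log a\le2L$, and hence $0\le\log|T|\le\log R\le2L/\varepsilon$. Proposition~\ref{prop:flux}(ii), the Claim and Lemma~\ref{lem:metric}(c) give
\[
\Big|\int_\Sigma\db h_L\wedge\Xi\Big|\le\frac CL\,\|d\log a\|_{L^2(S')}\Big(\int_{\Sigma\cap\{0\le\log|T|\le2L/\varepsilon\}}|\theta|^2\Big)^{1/2}\le\frac{C}{\sqrt L}.
\]
This again contradicts (\ref{eq:fluxarea}).
\end{proof}

\section{Second jets and rational curves}\label{sec:proofs}

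\subsection{Pluriclosed manifolds}

\begin{proof}[Proof of Theorem~\ref{teo:jet}]
Suppose that $|X(z)|\le C|z|^3$ near $p$. The linear part is zero, so the preceding sections apply. A solution starting at a small $z$ has speed at most $C|z|^3$ as long as its norm is at most $2|z|$. Hence
\begin{equation}\label{eq:cubic}
R(z)\ge c|z|^{-2}\qquad\text{for $z$ near $0$.}
\end{equation}

By Proposition~\ref{prop:small}(b), there are points $z\in\A$ with $R=R(z)$ arbitrarily large and $a(z)\le\rho^{1/9}$, where $\rho=R^{1/\mu}\le R$. Take $t_0$ as in Lemma~\ref{lem:annulus} and put $y(t)=\phi_{t_0+t}(z)$. Then $y(0)\in\partial B$, and $|y|\le C/\rho$ on the circle $|t|=2R$. By Lemma~\ref{lem:cover}, $y$ takes values in $B$ on the disc $|t|\le2R$ deprived of $N\le C\rho^{1/9}$ open discs of radius $N$. For large $R$ these discs lie in $\{|t|<R\}$.

Choose $x\in[0,\rho]$ at distance at least $\rho/(2N)$ from the $N$ centers. For large $R$, its distance from the discs is at least $\rho/(4N)$. The boundary of the union of the discs has length at most $2\pi N^2$. Cauchy's formula on the complement of this union gives
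\[
|y(x)|\le\frac C\rho+\frac{4N^3}{\rho}\le C\rho^{-2/3}.
\]
By (\ref{eq:cubic}), $R(y(x))\ge c\rho^{4/3}$. On the other hand, $\phi_{-x}(y(x))=y(0)\notin B$, so $R(y(x))\le\rho$. These two inequalities are incompatible for large $R$.
\end{proof}

\subsection{K\"ahler and Stein manifolds}

\begin{proof}[Proof of Theorem~\ref{teo:kahler}]
Choose $\sigma$ closed and let $z_j$ be given by Proposition~\ref{prop:small}(a). Let $y_j$ be the solution through $z_j$, translated as above so that $y_j(0)\in\partial B$. By Lemma~\ref{lem:cover}, after passing to a subsequence there is a fixed $N$ such that $y_j$ takes values in $B$ on the disc $|t|\le4R(z_j)$ deprived of $N$ discs of radius $N$. Passing to a further subsequence, we may assume that $y_j(0)\to q\in\partial B$ and that each of the $N$ centers converges in $\C\cup\{\infty\}$.

The solutions $y_j$ converge locally uniformly to $y(t)=\phi_t(q)$, which is not constant because $X(q)\ne0$. Since $R(z_j)\to\infty$, the solution $y$ takes values in $\overline B$ outside a bounded set. By Riemann's extension theorem it extends holomorphically to $t=\infty$. Then $X(y(t))=y'(t)\to0$ as $t\to\infty$. Thus $y(\infty)$ is a zero of $X$ in $\overline B$, and so it equals $p$.
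\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stein}]
A Stein manifold is K\"ahler and contains no rational curve, so (a) follows from Theorem~\ref{teo:kahler}. The same theorem gives (b) when the linear part is nilpotent. Otherwise, let $\nu\ne0$ be an eigenvalue of maximal modulus. No multiple $k\nu$ with $k\ge2$ is an eigenvalue. The classical theorem of Briot and Bouquet then provides a smooth invariant curve tangent to any eigenvector of $\nu$.
\end{proof}

\begin{obs}
The vector field $\sum z_j^2\,\partial/\partial z_j$ on $\C\PP(1)^n$ has an isolated zero with vanishing first jet. Hence the order of the jet in Theorem~\ref{teo:jet} is optimal in every dimension. Corollary~\ref{cor:stein}(a) holds, with the same proof, on every K\"ahler manifold with no rational curve through $p$.
\end{obs}

\begin{obs}\label{obs:limits}
Sections \ref{sec:exit} and \ref{sec:bott} make no use of the metric of $M$. Approximate idempotents therefore accumulate at every isolated nilpotent zero of a complete vector field, on any complex manifold. The condition $\partial\db\sigma=0$ enters only through Lemma~\ref{lem:area}. To treat an arbitrary manifold by this method, one would need Proposition~\ref{prop:small}(b) for the area defined by an arbitrary Hermitian metric. We have not been able to prove this.
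\end{obs}

\end{document}
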